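\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PH}{\mathbb P\mathcal H}
\newcommand{\PQ}{\mathbb P\mathcal Q}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vs}{\varsigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}


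\begin{document}

\title[Euler characteristics of strata of differentials]
{Euler characteristics of strata of differentials: closed formula,
square-tiled surfaces, large genus asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute in closed form the orbifold Euler characteristic of every
projectivized stratum of Abelian, quadratic or higher order
differentials, holomorphic or meromorphic. The answer is one Taylor
coefficient of an elementary function. It contains the Harer--Zagier
formula as a special case. The proof integrates the Riemann--Roch
theorem with respect to the Euler characteristic.

For holomorphic Abelian differentials we show that the Euler
characteristic can be read off from the count of square-tiled surfaces.
It is also a weighted count of ribbon graphs, whose first term counts
the $1$-cylinder separatrix diagrams. We determine its sign and its
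large genus asymptotics, uniformly over all strata, and we deduce that
the rational cohomology of the strata grows superexponentially with the
genus. We also obtain uniform asymptotics for holomorphic differentials
of any fixed higher order.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent\textbf{Masur--Veech volumes and Euler characteristics.}
A stratum of Abelian or quadratic differentials has two basic numerical
invariants: its Masur--Veech volume and the Euler characteristic of its
projectivization. For Abelian differentials the first one is well
understood. Eskin and Okounkov~\cite{EO} extracted it from the count of
square-tiled surfaces. Delecroix, Goujard, Zograf and
Zorich~\cite{DGZZ} evaluated the part of this count coming from surfaces
with one horizontal cylinder, and related it to the conjectural large
genus asymptotics of the volumes. These asymptotics were later proved by
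Aggarwal~\cite{Ag} and by Chen, M\"oller, Sauvaget and
Zagier~\cite{CMSZ}.

Much less is known about the second invariant. For the moduli space
$\cM_{g,r}$ of pointed curves it is given by the formula of Harer and
Zagier~\cite{HZ}. For strata, Costantini, M\"oller and
Zachhuber~\cite{CMZ} expressed it as a sum, over the level graphs of the
multi-scale compactification, of products of intersection numbers. They
evaluated this sum by computer in small genera. Their method was
extended to $k$-differentials in~\cite{CMS}. Costantini, Sauvaget and
Schmitt~\cite{CSS} derived from it a formula for the minimal strata
$\cH(2g-2)$. Loci of principal divisors in genus one are treated
in~\cite{BN}. To our knowledge, neither a closed formula nor large genus
asymptotics have been obtained for general strata.
\medskip

\noindent\textbf{Closed formula.}
Put $S(z)=\frac{\sinh(z/2)}{z/2}$. We prove in Theorem~\ref{th:main}
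that the projectivized stratum of $k$-differentials in genus $g$, with
labeled zeroes and poles of orders $m_1,\dots,m_r$, has orbifold Euler
characteristic
$$
(-1)^{r-1}\,(2g-3+r)!\cdot[z^{2g}]\;
\frac{S\big((m_1+k)z\big)\cdots S\big((m_r+k)z\big)}
{S(z)^2\,S(kz)^{2g-2+r}}\,.
$$
There is no restriction on the integers $k$ and $m_i$ other than
$\sum m_i=k(2g-2)$. When all of them vanish, this is the Harer--Zagier
formula. Similar products appear in the integrals of $\psi$-classes
computed in~\cite{BSSZ} and~\cite{CSS}.

The proof uses neither a compactification nor intersection theory. The
stratum is the locus in $\cM_{g,r}$ where a line bundle of degree zero
has a nonzero section. Its Euler characteristic is therefore the
integral of $h^0$ with respect to the Euler characteristic. The
Riemann--Roch theorem converts this integral into a sum over strata of
$(k-1)$-differentials. For $k=0$ the strata are Hurwitz spaces, to which
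the standard character methods of~\cite{Ju} and~\cite{OP} apply. It
remains to check that the closed expression obeys the same recursion,
and this is an application of the residue theorem.
\medskip

\noindent\textbf{Square-tiled surfaces and large genus asymptotics.}
For a stratum of holomorphic Abelian differentials the series in the
formula has a second meaning. Its coefficient of $z^{2g-2}$ gives the
number of $1$-cylinder separatrix diagrams found in~\cite{DGZZ}. The
Euler characteristic is the next nonzero coefficient. We use this to
write the Euler characteristic as a count of ribbon graphs weighted by
values of the zeta function (Theorem~\ref{th:diagrams}). We also recover
it from the generating function of all square-tiled surfaces
(Theorem~\ref{th:square:tiled}). The volume and the Euler characteristic
thus come from one quasimodular form. Norbury~\cite{No} found a
comparable phenomenon for lattice points in $\cM_{g,r}$.

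Theorem~\ref{th:Abelian} shows that the Euler characteristic never
vanishes. It also shows that for a stratum $\cH$ of dimension $d$
$$
\chi(\PH)\sim(-1)^{d-1}\,\frac{(d-3)!}{2\,(\log d)^2}\,\Vol\cH
$$
uniformly as the genus grows. It follows that the total Betti number of
$\cH$ is at least $d!/C^d$ (Corollary~\ref{cor:Betti}).

Our method does not separate the even and odd spin components of a
stratum. For them we only propose Conjecture~\ref{conj:spin}.
\medskip

\noindent\textbf{Structure of the paper.}
Section~\ref{s:formula} proves the closed formula.
Section~\ref{s:applications} states and then proves its consequences for
square-tiled surfaces and for large genera.
Appendix~\ref{a:Euler} recalls the rules for computing with orbifold
Euler characteristics. Appendix~\ref{a:tables} lists values for
low-dimensional strata, together with independent checks.

%####################################################################
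\section{Closed formula}
\label{s:formula}

\subsection{Statement of the formula}

Let $g\ge0$ and $r\ge1$ be such that
$$
n:=2g-2+r
$$
is positive. For $k\in\Z$ and $m=(m_1,\dots,m_r)\in\Z^r$ with
$\sum m_i=k(2g-2)$ put
$$
\cP^k_g(m)=\Big\{(C,P_1,\dots,P_r)\in\cM_{g,r}\ \Big|\
\mathcal O_C\big(\textstyle\sum m_iP_i\big)\simeq K_C^{\otimes k}\Big\}\,.
$$
This is the space of $k$-differentials with divisor $\sum m_iP_i$,
considered up to a scalar. The points $P_i$ are always labeled, and
$\chi$ always denotes the orbifold Euler characteristic. We write
$$
\vs(z)=2\sinh(z/2)\,,\qquad S(z)=\vs(z)/z\,,
$$
and we denote by $[z^j]$ the coefficient of $z^j$.

\begin{Theorem}
\label{th:main}
For all $g$, $k$ and $m$ as above,
\begin{equation}
\label{eq:main}
\chi\big(\cP^k_g(m)\big)=(-1)^{r-1}(n-1)!\cdot[z^{2g}]\;
\frac{\prod_{i=1}^r S\big((m_i+k)z\big)}{S(z)^2\,S(kz)^{n}}\,.
\end{equation}
\end{Theorem}

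For $k=1$ and $m_i\ge0$ the space $\cP^1_g(m)$ is the projectivized
stratum $\PH(m)=\cH(m)/\C^*$. For $k=2$ and $m_i\ge-1$ it is the
projectivized stratum $\PQ(m)$, together with the locus $\PH(m/2)$ of
squares when all $m_i$ are even. This gives the following statement.

\begin{Corollary}
\label{cor:strata}
For strata of Abelian and of quadratic differentials one has
\begin{align*}
\chi\big(\PH(m)\big)&=(-1)^{r-1}(n-1)!\cdot[z^{2g}]\,
\frac{\prod_i S\big((m_i+1)z\big)}{S(z)^{n+2}}\,,\\
\chi\big(\PQ(m)\big)&=(-1)^{r-1}(n-1)!\cdot[z^{2g}]\,
\frac{\prod_i S\big((m_i+2)z\big)}{S(z)^2S(2z)^{n}}
-\chi\big(\PH(m/2)\big)\,.
\end{align*}
The last term is present only when all $m_i$ are even.
\end{Corollary}

For general $k\ge1$, the Euler characteristic of the locus of primitive
$k$-differentials follows from~\eqref{eq:main} by M\"obius inversion.

\begin{Example}
We have $\log S(z)=\frac{z^2}{24}-\frac{z^4}{2880}+\cdots$. Hence
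$$
\chi\big(\PH(2)\big)=2!\cdot[z^4]\frac{S(3z)}{S(z)^5}=-\frac1{40}\,.
$$
The second formula of Corollary~\ref{cor:strata} returns $0$ for
$\cQ(1,-1)$, $\cQ(3,1)$ and $\cQ(4)$. These strata are indeed
empty~\cite{MS}.
\end{Example}

In genus zero $\cP^k_0(m)=\cM_{0,r}$, and both sides
of~\eqref{eq:main} equal $(-1)^{r-1}(r-3)!$. For the rest of this
section we fix $g\ge1$. Denote the left-hand side of~\eqref{eq:main} by
$E(k;m)$ and the right-hand side by $E^*(k;m)$. We put both equal to zero
when $\sum m_i\ne k(2g-2)$. They share two obvious properties:
\begin{equation}
\label{eq:obvious}
\begin{aligned}
E(-k;-m)&=E(k;m)\,,&\qquad E(k;m,0)&=-n\,E(k;m)\,,\\
E^*(-k;-m)&=E^*(k;m)\,,&\qquad E^*(k;m,0)&=-n\,E^*(k;m)\,.
\end{aligned}
\end{equation}
The second identity for $E$ holds because an additional marked point
ranges over a surface of Euler characteristic $-n$.

\subsection{Principal divisors and Hurwitz numbers}

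\begin{Proposition}
\label{pr:level:0}
If $m\ne(0,\dots,0)$, then $E(0;m)=E^*(0;m)$.
\end{Proposition}

\begin{proof}
By~\eqref{eq:obvious} we may assume that no $m_i$ vanishes. A point of
$\cP^0_g(m)$ carries a function $f$ with divisor $\sum m_iP_i$, unique up
to a scalar. By the Riemann--Hurwitz formula, the total ramification of
$f$ over $\C^*$ equals $n$.

Consider the locus where $f$ has exactly $t$ critical values in $\C^*$,
with $1\le t\le n$. Together with $0$ and $\infty$, these values define a
point of the orbifold $\cM_{0,t+2}/\mathfrak S_t$. The Euler
characteristic of this orbifold is $(-1)^{t-1}/t$. The fiber over any of
its points consists of finitely many covers. Their number $H_t$, counted
with weights $1/|\Aut|$, does not depend on the point. Therefore
\begin{equation}
\label{eq:derivative}
E(0;m)=\sum_{t}\frac{(-1)^{t-1}}{t}\,H_t=H'(0)\,,\qquad
\text{where }\ H(\theta)=\sum_t\binom{\theta}{t}H_t\,.
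\end{equation}

For a positive integer $\theta$, the number $H(\theta)$ counts the covers
whose critical values in $\C^*$ lie among $\theta$ given points. For
$\sigma\in\mathfrak S_N$ let $|\sigma|$ be $N$ minus the number of cycles
of $\sigma$. By a theorem of Jucys~\cite{Ju}, the central element
$\sum_\sigma x^{|\sigma|}\sigma$ acts in the irreducible representation
$\lambda$ as the scalar $\prod_{\square\in\lambda}(1+x\,c(\square))$.
Here $c(\square)$ is the content of a box. By the Frobenius formula,
possibly disconnected covers are thus counted by the series
$$
\tau_\theta=\sum_\lambda s_\lambda(p)\,s_\lambda(p')
\prod_{\square\in\lambda}\big(1+x\,c(\square)\big)^\theta\,,
$$
in which the Schur functions are expressed through the power sums $p_j$
and $p'_j$. Connected covers are counted by $\log\tau_\theta$.

Let $\partial_m$ be the operation which applies $\partial/\partial p_{m_i}$
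for each $m_i>0$, applies $\partial/\partial p'_{-m_i}$ for each $m_i<0$,
and then sets $p=p'=0$. We have
$H(\theta)=[x^n]\,\partial_m\log\tau_\theta$, and both sides are
polynomials in $\theta$. Differentiating at $\theta=0$ and using
$[x^n]\log(1+xc)=(-1)^{n-1}(n-1)!\,[z^n]e^{zc}$, we get
\begin{equation}
\label{eq:contents}
E(0;m)=(-1)^{n-1}(n-1)!\,[z^n]\,\partial_m\Big(\frac1{\tau_0}
\sum_\lambda s_\lambda(p)s_\lambda(p')
\sum_{\square\in\lambda}e^{z\,c(\square)}\Big)\,.
\end{equation}

We now use a standard consequence of the boson--fermion correspondence.
The operator
$$
[w^0]\ \exp\Big(\sum_{j\ge1}\frac{\vs(jz)}{j}\,w^j p_j\Big)
\exp\Big(\sum_{j\ge1}\vs(jz)\,w^{-j}\frac{\partial}{\partial p_j}\Big)
$$
multiplies $s_\lambda(p)$ by
$1+\vs(z)^2\sum_{\square\in\lambda}e^{z\,c(\square)}$. (It is the
operator $\vs(z)\mathcal E_0(z)$ of~\cite[\S2]{OP}.) Apply it to
$\tau_0=\exp\big(\sum_j p_jp'_j/j\big)$. We see that the expression in
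parentheses in~\eqref{eq:contents} equals
$$
\frac1{\vs(z)^2}\bigg([w^0]\exp\Big(\sum_{j\ge1}\frac{\vs(jz)}{j}
\big(p_jw^j+p'_jw^{-j}\big)\Big)-1\bigg)\,.
$$
Since $\sum m_i=0$, the operation $\partial_m$ turns this into
$$
\frac1{\vs(z)^2}\prod_i\frac{\vs(|m_i|z)}{|m_i|}
=z^{r-2}\,\frac{\prod_i S(m_iz)}{S(z)^2}\,.
$$
As $n-(r-2)=2g$, formula~\eqref{eq:contents} becomes $E^*(0;m)$.
\end{proof}

\subsection{Riemann--Roch relation}

Now let $k\in\Z$ and $m\in\Z^r$ be arbitrary, with no condition on
$\sum m_i$. Define
\begin{equation}
\label{eq:I}
I(k;m)=\sum_{t\ge0}\frac1{t!}\ \sum_{c_i\ge m_i}\ \sum_{e_j\ge1}
E(k;c_1,\dots,c_r,e_1,\dots,e_t)\,.
\end{equation}
Define $I^*(k;m)$ by the same sum with $E^*$ in place of $E$. Only the
terms with $\sum c_i+\sum e_j=k(2g-2)$ contribute, so both sums are
finite. In particular,
\begin{equation}
\label{eq:one:term}
I(k;m)=E(k;m)\quad\text{and}\quad I^*(k;m)=E^*(k;m)
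\qquad\text{if }\sum m_i=k(2g-2)\,.
\end{equation}
Put
$$
\rho(k;m)=k(2g-2)-\sum m_i+1-g\,.
$$

\begin{Proposition}
\label{pr:RR}
One has
$\ I(k;m)-I(1-k;-m)=\rho(k;m)\,\chi(\cM_{g,r})$.
\end{Proposition}

\begin{proof}
Write $D=\sum m_iP_i$. Let $X$ be the space of pointed curves
$(C,P_1,\dots,P_r)$ endowed with a line in
$H^0\big(C,K_C^{\otimes k}(-D)\big)$. We compute $\chi(X)$ in two ways.

A nonzero section is a $k$-differential. It has some order $c_i\ge m_i$
at $P_i$, and it has some number $t$ of other zeroes, of orders
$e_1,\dots,e_t\ge1$. Numbering these zeroes in all $t!$ ways, we obtain
the points of the spaces $\cP^k_g(c,e)$. Hence $\chi(X)=I(k;m)$.

On the other hand, the fibers of $X\to\cM_{g,r}$ are projective spaces,
and the projectivization of a vector space of dimension $h$ has Euler
characteristic $h$. Therefore
$$
I(k;m)=\int_{\cM_{g,r}}h^0\big(C,K_C^{\otimes k}(-D)\big)\,d\chi\,.
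$$
It remains to integrate the Riemann--Roch identity
\[
h^0\big(K_C^{\otimes k}(-D)\big)-h^0\big(K_C^{\otimes(1-k)}(D)\big)
=\rho(k;m)\,.\qedhere
\]
\end{proof}

\subsection{The same relation for the closed expression}

Put
$$
\chi^*_{g,r}=E^*(0;0,\dots,0)=(-1)^{r-1}(n-1)!\,[z^{2g}]\,S(z)^{-2}\,.
$$

\begin{Proposition}
\label{pr:residue}
One has
$\ I^*(k;m)-I^*(1-k;-m)=\rho(k;m)\,\chi^*_{g,r}$.
\end{Proposition}

\begin{proof}
For $a\in\Z$ introduce the series
$$
\Psi_a(y)=\sum_{j\ge a}S(jz)\,y^j
=S\Big(z\,y\frac{\partial}{\partial y}\Big)\frac{y^a}{1-y}\,.
$$
It is a power series in $z$ with coefficients in the ring
$\Q[y,y^{-1},(1-y)^{-1}]$, and its constant term $y^a/(1-y)$ is
invertible in this ring. Hence
$$
R_{k,m}(y)=[z^{2g}]\ \frac{\prod_i\Psi_{m_i+k}(y)}{S(z)^2\,\Psi_k(y)^n}
$$
is a rational function of $y$ with no poles outside $\{0,1,\infty\}$.
\smallskip

\emph{Residue at $0$.}
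In the sum defining $I^*(k;m)$, record $\sum c_i+\sum e_j$ by a power of
$y$. The sum over $c_i$ gives $y^{-k}\Psi_{m_i+k}$. The sum over each
$e_j$ gives $W=y^{-k}\Psi_k-S(kz)$. The sum over $t$ is then
$$
\sum_{t\ge0}(-1)^t\,\frac{(n+t-1)!}{t!}\,\frac{W^t}{S(kz)^{n+t}}
=\frac{(n-1)!}{\big(S(kz)+W\big)^n}=(n-1)!\,\frac{y^{kn}}{\Psi_k^{\,n}}\,.
$$
We need the coefficient of $y^{k(2g-2)}=y^{kn-kr}$. Thus
\begin{equation}
\label{eq:res:0}
I^*(k;m)=(-1)^{r-1}(n-1)!\,\Res_{y=0}R_{k,m}(y)\frac{dy}{y}\,.
\end{equation}

\emph{Residue at $\infty$.}
The substitution $y\mapsto1/y$ sends $y^a/(1-y)$ to $-y^{1-a}/(1-y)$.
Since $S$ is even, $\Psi_a(1/y)=-\Psi_{1-a}(y)$. Since $n-r$ is even, it
follows that $R_{k,m}(1/y)=R_{1-k,-m}(y)$. By~\eqref{eq:res:0},
\begin{equation}
\label{eq:res:infty}
I^*(1-k;-m)=-(-1)^{r-1}(n-1)!\,\Res_{y=\infty}R_{k,m}(y)\frac{dy}{y}\,.
\end{equation}

\emph{Residue at $1$.}
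Set $y=e^{-u}$, so that $dy/y=-du$. By~\eqref{eq:res:0},
\eqref{eq:res:infty} and the residue theorem, it suffices to prove that
\begin{equation}
\label{eq:res:1}
[u^{-1}]\,R_{k,m}(e^{-u})=\rho(k;m)\,[z^{2g}]\,S(z)^{-2}\,.
\end{equation}
We work in $\Q((u))[[z]]$ and give the monomial $u^iz^j$ degree $i+j$. We
have
$$
\frac{e^{-au}}{1-e^{-u}}=\frac1u+\Big(\frac12-a\Big)+O(u)\,,
$$
and the operator $S(z\,\partial/\partial u)$ preserves the degree. Hence
$$
\Psi_a=\ell+\Big(\frac12-a\Big)+(\text{degree}\ge1)\,,\qquad
\ell=S\Big(z\frac{\partial}{\partial u}\Big)\frac1u
=\frac1z\log\frac{u+z/2}{u-z/2}\,,
$$
where $\ell$ is homogeneous of degree $-1$. Note that
$$
\sum_i\Big(\frac12-m_i-k\Big)-n\Big(\frac12-k\Big)=\rho(k;m)\,.
$$
Since $S(z)^{-2}=1+O(z^2)$, we obtain
$$
\frac{\prod_i\Psi_{m_i+k}}{S(z)^2\,\Psi_k^{\,n}}
=\ell^{\,2-2g}+\rho(k;m)\,\ell^{\,1-2g}+(\text{degree}\ge2g)\,.
$$
The monomial $z^{2g}u^{-1}$ has degree $2g-1$, so it occurs only in the
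second term. To find its coefficient in $\ell^{\,1-2g}$, put $z=1$ and use
$\ell$ as a local coordinate at $u=\infty$. Then
$u=\frac12\coth(\ell/2)$ and $du=-d\ell/\vs(\ell)^2$. The coefficient
equals
$$
-\Res_{u=\infty}\ell^{\,1-2g}\,du
=\Res_{\ell=0}\frac{\ell^{\,1-2g}\,d\ell}{\vs(\ell)^2}
=[\ell^{\,2g}]\,S(\ell)^{-2}\,.
$$
This proves~\eqref{eq:res:1}.
\end{proof}

\subsection{Induction on the order of the differential}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first complete the case $k=0$ by showing that
\begin{equation}
\label{eq:HZ}
\chi(\cM_{g,r})=\chi^*_{g,r}\,.
\end{equation}
This is the Harer--Zagier formula~\cite{HZ}, and it also follows from
what we have proved. By~\eqref{eq:obvious} it is enough to treat $r=1$.
Take $k=0$ and $m=(-2g)$, so that $\rho(k;m)=g+1$. The sums $I(1;2g)$ and
$I^*(1;2g)$ are empty. Propositions~\ref{pr:RR} and~\ref{pr:residue}
therefore give
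$$
I(0;-2g)-I^*(0;-2g)=(g+1)\big(\chi(\cM_{g,1})-\chi^*_{g,1}\big)\,.
$$
By Proposition~\ref{pr:level:0}, the two sums on the left agree term by
term, except possibly for the term with $t=0$ and $c_1=0$. So the
left-hand side equals $\chi(\cM_{g,1})-\chi^*_{g,1}$. Since $g\ge1$, this
forces~\eqref{eq:HZ}.

Now let $k\ge1$, and assume that $E(k-1;\cdot)=E^*(k-1;\cdot)$ for any
number of marked points. By~\eqref{eq:obvious} we also have
$E(1-k;\cdot)=E^*(1-k;\cdot)$, and hence $I(1-k;\cdot)=I^*(1-k;\cdot)$.
Propositions~\ref{pr:RR} and~\ref{pr:residue}, together
with~\eqref{eq:HZ}, yield $I(k;\cdot)=I^*(k;\cdot)$.
By~\eqref{eq:one:term} we conclude that $E(k;\cdot)=E^*(k;\cdot)$.
Negative values of $k$ are covered by~\eqref{eq:obvious}.
\end{proof}

%####################################################################
\section{Square-tiled surfaces and large genera}
\label{s:applications}

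In this section $m=(m_1,\dots,m_r)$ has positive entries. Unless another
value of $k$ is specified, $m$ is a partition of $2g-2$. We then write
$\mu_i=m_i+1$. Thus $n=\sum\mu_i$ is the dimension of $\PH(m)$, and
$d=n+1$ is the dimension of $\cH(m)$.

The results are stated in sections~\ref{ss:statements}
and~\ref{ss:asymptotics}. They are proved in
sections~\ref{ss:contour}--\ref{ss:Betti}.

\subsection{Contribution of separatrix diagrams}
\label{ss:statements}

Consider ribbon graphs with $r$ labeled vertices of valences
$2\mu_1,\dots,2\mu_r$. We assume that the edges are directed, and that
incoming and outgoing edges alternate at every vertex. Each boundary
component of such a graph is either a bottom or a top one. Let $N_j(m)$
be the number of these graphs having one bottom component and $j$ top
components, counted with weights $1/|\Aut|$.

The graphs counted by $N_1(m)$ are the $1$-cylinder separatrix diagrams.
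By~\cite{DGZZ}, they contribute $2\zeta(d)N_1(m)/(d-2)!$ to the
Masur--Veech volume of $\cH(m)$. The graphs with $j>1$ are not realized
by any translation surface, but they enter the Euler characteristic.

\begin{Theorem}
\label{th:diagrams}
For every stratum of holomorphic Abelian differentials,
$$
\chi\big(\PH(m)\big)=(-1)^{r-1}\sum_{h=1}^g\zeta(1-2h)\,N_{2h-1}(m)\,.
$$
\end{Theorem}

Next, let $F_m(q)=\sum q^{\,\operatorname{Area}}/|\Aut|$, where the sum is
taken over all connected square-tiled surfaces in $\cH(m)$. Eskin and
Okounkov~\cite{EO} proved that $F_m$ is a finite sum
$\sum_w F_m^{(w)}$ of quasimodular forms of weights $w\ge0$. The volume of
the stratum is determined by the behavior of $F_m$ as $q\to1$. The Euler
characteristic is found at $q=0$.

\begin{Theorem}
\label{th:square:tiled}
For every stratum of holomorphic Abelian differentials,
$$
\chi\big(\PH(m)\big)=\sum_w w\cdot F_m^{(w)}\big|_{q=0}\,.
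$$
\end{Theorem}

\begin{Example}
For $\cH(2)$ we have $N_1=N_3=1/3$. These numbers come from the diagram
$\mathcal D_1$ and from the non-realizable diagram $\mathcal D_3$
of~\cite[Appendix~A]{DGZZ}. Theorem~\ref{th:diagrams} gives
$\frac13\big(-\frac1{12}+\frac1{120}\big)=-\frac1{40}$.

The number of surfaces with $N$ squares in $\cH(2)$ is
$\frac38\big(\sigma_3(N)-(2N-1)\sigma_1(N)\big)$. The components of $F_m$
of weights $4$ and $2$ therefore have constant terms
$\frac38\cdot\frac1{240}$ and $-\frac38\cdot\frac1{24}$.
Theorem~\ref{th:square:tiled} gives
$\frac38\big(\frac4{240}-\frac2{24}\big)=-\frac1{40}$ again.
\end{Example}

\subsection{Asymptotics in large genera}
\label{ss:asymptotics}

Put
$$
A=\frac{(n-1)!}{\mu_1\cdots\mu_r}\,,\qquad
P(t)=\prod_{i=1}^r\big((1-t)^{\mu_i}-(-t)^{\mu_i}\big)\,.
$$
Since $\sum m_i$ is even, an even number of the $\mu_i$ are even. Hence
$P(1-t)=P(t)$, and $P\ge0$ on $[0,1]$.

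\begin{Theorem}
\label{th:Abelian}
For every stratum of holomorphic Abelian differentials,
\begin{equation}
\label{eq:integrals}
\chi\big(\PH(m)\big)=(-1)^nA\int_0^1
\frac{P(t)\,dt}{\pi^2+\log^2\frac{t}{1-t}}\,,
\qquad
N_1(m)=A\int_0^1P(t)\,dt\,.
\end{equation}
In particular, $0<(-1)^n\chi(\PH(m))<N_1(m)/\pi^2$. Moreover,
\begin{equation}
\label{eq:asymptotics}
\chi\big(\PH(m)\big)=(-1)^n\,
\frac{2\,(n-2)!}{(m_1+1)\cdots(m_r+1)\,(\log n)^2}
\Big(1+O\Big(\frac1{\log n}\Big)\Big)\,,
\end{equation}
where the implied constant is absolute.
\end{Theorem}

The second formula in~\eqref{eq:integrals} is due to Boccara~\cite{Bo}.
Combining~\eqref{eq:asymptotics} with the asymptotics
$\Vol\cH(m)\sim4/\prod(m_i+1)$ of~\cite{Ag} and~\cite{CMSZ}, we get the
relation with the volume announced in the Introduction.

\begin{Theorem}
\label{th:higher}
Fix $k\ge2$. As $g\to\infty$, uniformly over all partitions $m$ of
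$k(2g-2)$,
$$
\chi\big(\cP^k_g(m)\big)\sim(-1)^{r-1}\,
\frac{2\,k^n\,(n-1)!}
{\Gamma(1-1/k)\;n^{1/k}\log n\;\prod_i(m_i+k)}\,.
$$
For $k=2$ the same asymptotics hold for $\chi(\PQ(m))$.
\end{Theorem}

\begin{Corollary}
\label{cor:Betti}
The alternating sum of the rational Betti numbers of $\PH(m)$ also
satisfies~\eqref{eq:asymptotics}. There is an absolute constant $C$ such
that the total dimensions of $H^*(\PH(m);\Q)$ and of $H^*(\cH(m);\Q)$ are
at least $d!/C^d$.
\end{Corollary}

The connected components of the strata are classified in~\cite{KZ}. The
hyperelliptic ones are covered by spaces of configurations of points on
the sphere, which gives
$$
\chi\big(\PH^{hyp}(2g-2)\big)=\frac{-1}{4g(2g+1)}\,,\quad
\chi\big(\PH^{hyp}(g-1,g-1)\big)=\frac1{(2g+1)(2g+2)}\,.
$$
Corollary~\ref{cor:strata} thus determines the Euler characteristic of
every component, unless $g\ge4$ and all $m_i$ are even. We have no proof
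of the following statement, which would settle the remaining case. We
have checked it for $\cH(2)$, $\cH(4)$ and $\cH(2,2)$.

\begin{Conjecture}
\label{conj:spin}
If all $m_i$ are even, then the Euler characteristics of the loci of even
and of odd spin parity in $\PH(m)$ satisfy
$$
\chi^{even}-\chi^{odd}=\frac{(-1)^{r-1}(n-1)!}{2^g}\,[z^{2g}]\,
\frac{\cosh^2(z/2)\,\prod_iS(\mu_iz)}{S(z)^{n+2}}\,.
$$
\end{Conjecture}

\subsection{A contour integral}
\label{ss:contour}

Introduce the function
$$
G(z)=\frac{\prod_i\vs(\mu_iz)}{\vs(z)^{n+2}}
=\frac1{\vs(z)^2}\cdot\frac{\prod_i(1-e^{-\mu_iz})}{(1-e^{-z})^n}\,.
$$
In this notation Corollary~\ref{cor:strata} reads
\begin{equation}
\label{eq:chi:G}
\chi\big(\PH(m)\big)=(-1)^{r-1}A\,\Res_{z=0}G(z)\frac{dz}{z}\,.
\end{equation}

\begin{Lemma}
\label{lm:contour}
Let $\phi$ be a meromorphic function in the strip $|\Im z|\le\pi$, of at
most polynomial growth and with no pole other than $0$. Then
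$$
\Res_{z=0}\phi(z)G(z)\,dz=
\int_0^1\frac{\phi(x+i\pi)-\phi(x-i\pi)}{2\pi i}\,P(t)\,dt\,,
\qquad x=\log\frac{1-t}{t}\,.
$$
In particular,
\begin{equation}
\label{eq:coth}
\Res_{z=0}\frac{\vs'(z)}{\vs(z)}\,G(z)\,dz=0\,.
\end{equation}
\end{Lemma}

\begin{proof}
The function $G$ is $2\pi i$-periodic and decays exponentially as
$\Re z\to\pm\infty$. Its only pole in the strip is $0$. Integrate
$\phi\,G$ over the boundary of the strip. For $z=x\pm i\pi$ and
$t=1/(1+e^x)$ we have
$$
\frac{1-e^{-\mu z}}{(1-e^{-z})^\mu}=(1-t)^\mu-(-t)^\mu\,,\qquad
\frac{dx}{\vs(z)^2}=-\frac{dx}{4\cosh^2(x/2)}=-|dt|\,.
$$
This gives the formula. Equation~\eqref{eq:coth} follows because
$\vs'/\vs=\frac12\coth(z/2)$ is $2\pi i$-periodic.
\end{proof}

\subsection{Proofs based on the Frobenius formula}

Denote by $\tr_\lambda$ the irreducible character of the symmetric group
indexed by $\lambda$. Denote by $\tr_b$ the character of the hook with leg
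$b$, that is, of the $b$-th exterior power of the standard
representation. We use two elementary identities. For a permutation $\nu$
with cycles of lengths $\nu_1,\nu_2,\dots$ one has
\begin{equation}
\label{eq:hooks}
\sum_b(-y)^b\tr_b(\nu)=\frac{\prod_i(1-y^{\nu_i})}{1-y}\,.
\end{equation}
The substitution $w=e^z-1$ in $\Res_{w=0}(1+w)^vw^{-n-1}dw$ gives
\begin{equation}
\label{eq:binomial}
\binom vn=\Res_{z=0}\frac{e^{(v-(n-1)/2)z}}{\vs(z)^{n+1}}\,dz\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:diagrams}]
We start with a computation which goes back to Stanley~\cite{St}. Fix a
permutation $\nu\in\mathfrak S_n$ with labeled cycles of lengths
$\mu_1,\dots,\mu_r$. It describes the vertices of the graph. The bottom
component is an $n$-cycle $\sigma$, and the top components are the cycles
of $\sigma\nu$. Hence $\mu_1\cdots\mu_r\,N_j$ is the number of $n$-cycles
$\sigma$ such that $\sigma\nu$ has $j$ cycles.

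For $\pi\in\mathfrak S_n$ one has
$$
x^{\#\text{cycles}(\pi)}=\frac1{n!}\sum_\lambda\dim\lambda\cdot
\tr_\lambda(\pi)\prod_{\square\in\lambda}\big(x+c(\square)\big)\,.
$$
The sum of $\tr_\lambda(\sigma\nu)$ over all $n$-cycles $\sigma$ vanishes
unless $\lambda$ is a hook. For the hook with leg $b$ it equals
$(n-1)!\,(-1)^b\tr_b(\nu)/\dim\lambda$. Using~\eqref{eq:binomial} and
then~\eqref{eq:hooks} with $y=e^{-z}$, we find
$$
\sum_jN_j\,x^j=A\sum_b(-1)^b\tr_b(\nu)\binom{x+n-1-b}{n}
=A\,\Res_{z=0}e^{xz}G(z)\,dz\,.
$$
In other words,
\begin{equation}
\label{eq:Nj}
j!\,N_j=A\,\Res_{z=0}z^jG(z)\,dz\,.
\end{equation}
Since $G$ has a pole of order $2g$, this vanishes for $j\ge2g$. Now
substitute the expansion
$$
\frac1z=\frac{\vs'(z)}{\vs(z)}+\sum_{h\ge1}\zeta(1-2h)\,
\frac{z^{2h-1}}{(2h-1)!}
$$
into~\eqref{eq:chi:G}, and apply~\eqref{eq:coth} and~\eqref{eq:Nj}.
\end{proof}

\begin{Remark}
Formula~\eqref{eq:Nj} with $j=1$ says that
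$$
N_1(m)=(n-1)!\,[z^{2g-2}]\,\frac{\prod_iS(\mu_iz)}{S(z)^{n+2}}\,.
$$
By Theorem~\ref{th:main}, this equals
$(-1)^{r-1}\chi\big(\cP^1_{g-1}(m,-1,-1)\big)$. So the number of
$1$-cylinder diagrams is, up to sign, the Euler characteristic of a
stratum with two simple poles.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{th:square:tiled}]
We recall the setting of~\cite{EO}. For a partition $\lambda$ of $N$ put
$$
\mathbf p_j(\lambda)=\sum_{i\ge1}\Big(\big(\lambda_i-i+\tfrac12\big)^j
-\big(-i+\tfrac12\big)^j\Big)+(1-2^{-j})\zeta(-j)\,,
$$
$$
f(\lambda)=\frac{N^{\underline n}}{\mu_1\cdots\mu_r}\cdot
\frac{\tr_\lambda(\mu_1,\dots,\mu_r,1^{N-n})}{\dim\lambda}\,.
$$
Here $N^{\underline n}=N(N-1)\cdots(N-n+1)$, and $f(\lambda)=0$ for $N<n$.
For a function $\phi$ on partitions, let
$\langle\phi\rangle=\sum\phi(\lambda)q^{|\lambda|}\big/\sum q^{|\lambda|}$.
We use three known facts.
\begin{itemize}
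\item The function $f$ is a polynomial in the $\mathbf p_j$~\cite{KO}.
\item Give $\mathbf p_j$ weight $j+1$. If $\phi$ is a monomial of weight
$w$, then $\langle\phi\rangle$ is quasimodular of weight $w$~\cite{BO}.
\item The series $\langle f\rangle$ counts possibly disconnected
square-tiled surfaces with zeroes of orders $m_i$ and with no unramified
component~\cite{EO}. Thus $\langle f\rangle-F_m$ is a sum of products of
at least two series $F_{m'}$.
\end{itemize}

For a sum $F$ of quasimodular forms put
$\delta F=\sum_w wF^{(w)}|_{q=0}$. The functional $\delta$ satisfies the
Leibniz rule at $q=0$, and all series $F_{m'}$ vanish at $q=0$. Hence
$\delta F_m=\delta\langle f\rangle$. Since
$\langle\phi\rangle|_{q=0}=\phi(\varnothing)$, Euler's identity for
weighted homogeneous polynomials gives
\begin{equation}
\label{eq:delta}
\delta F_m=\sum_{j\ge1}\beta_{j+1}f_j\,,\qquad
f_j=\frac{\partial f}{\partial\mathbf p_j}(\varnothing)\,,\quad
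\beta_{j+1}=(j+1)\,\mathbf p_j(\varnothing)\,.
\end{equation}
The numbers $\beta_j$ are the values of the Bernoulli polynomials at
$1/2$. Thus $\sum_{j\ge0}\beta_jz^j/j!=z/\vs(z)$, with $\beta_0=1$ and
$\beta_1=0$.

We find the polynomial $Q(x)=\sum_jf_jx^j$ by evaluating $f$ on hooks. For
$\lambda=(a+1,1^b)$ put $N=a+b+1$ and $x=a+\frac12$. Then
$$
\mathbf p_j(\lambda)-\mathbf p_j(\varnothing)=x^j-(x-N)^j\,.
$$
So $f(\lambda)$ is a polynomial in $x$ and $N$ of the form
$N\,Q'(x)+O(N^2)$.

On the other hand, write $\prod_i(1-y^{\mu_i})=\sum_jc_jy^j$. For
$a,b\ge n$, identity~\eqref{eq:hooks} gives
$$
\tr_\lambda(\mu_1,\dots,\mu_r,1^{N-n})=
\sum_j(-1)^jc_j\binom{N-n-1}{b-j}\,.
$$
Since $\dim\lambda=\binom{N-1}{b}$, we obtain
$$
(N-n)\,f(\lambda)=\frac{N}{\mu_1\cdots\mu_r}
\sum_j(-1)^jc_j\,b^{\underline j}\,a^{\underline{n-j}}\,.
$$
This is an identity of polynomials in $a$ and $b$. Divide it by $N$ and
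set $N=0$. Then $b=-a-1$, and
$(-1)^jb^{\underline j}a^{\underline{n-j}}=(a+j)^{\underline n}$.
With~\eqref{eq:binomial} we get
$$
Q'(x)=-A\sum_jc_j\binom{x-\frac12+j}{n}
=(-1)^{r-1}A\,\Res_{z=0}e^{xz}\vs(z)G(z)\,dz\,.
$$
Hence $Q(x)$ is given by the same residue with $e^{xz}$ replaced by
$(e^{xz}-1)/z$.

According to~\eqref{eq:delta}, we must now replace each $x^j$ by
$\beta_{j+1}$. This turns $e^{xz}-1$ into $(z/\vs(z))'$. Therefore
$$
\delta F_m=(-1)^{r-1}A\,\Res_{z=0}
\Big(\frac1z-\frac{\vs'(z)}{\vs(z)}\Big)G(z)\,dz\,.
$$
By~\eqref{eq:coth} and~\eqref{eq:chi:G}, this equals $\chi(\PH(m))$.
\end{proof}

\subsection{Proofs of the asymptotic formulas}

\begin{proof}[Proof of Theorem~\ref{th:Abelian}]
Apply Lemma~\ref{lm:contour} to~\eqref{eq:chi:G} with $\phi=1/z$, and
to~\eqref{eq:Nj} with $\phi=z$. Since $n\equiv r\pmod2$, this
gives~\eqref{eq:integrals}.

By symmetry, the first integral in~\eqref{eq:integrals} is twice the
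integral over $[0,1/2]$. As $\mu_i\ge2$, on this interval
$$
0\le P(t)\le\prod_i\big((1-t)^2+t^2\big)^{\mu_i/2}\le e^{-nt/2}\,.
$$
Put $t=u/n$. The ranges $u<n^{-1/4}$ and $u>n^{1/4}$ contribute
$O(n^{-5/4})$ in total. In the remaining range, using $r\le n$ and
$\mu_i\ge2$, we have
$$
P(t)=(1-t)^n\prod_i\Big(1-\Big(\frac{-t}{1-t}\Big)^{\mu_i}\Big)
=e^{-u}\big(1+O(n^{-1/2})\big)\,,
$$
$$
\frac1{\pi^2+\log^2\frac t{1-t}}
=\frac1{(\log n)^2}\Big(1+O\Big(\frac{1+|\log u|}{\log n}\Big)\Big)\,.
$$
So the integral over $[0,1]$ equals
$\frac{2}{n(\log n)^2}\big(1+O(1/\log n)\big)$, which
proves~\eqref{eq:asymptotics}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:higher}]
Put $a_i=m_i+k$. Then $a_i\ge k+1$ and $\sum a_i=kn$.
Theorem~\ref{th:main} takes the form
$$
\chi\big(\cP^k_g(m)\big)=(-1)^{r-1}\frac{k^n(n-1)!}{\prod_ia_i}\,
\Res_{z=0}\Phi(z)\,dz\,,
$$
where, with $p=e^{-z}$,
$$
\Phi(z)=\frac{\prod_i\vs(a_iz)}{z\,\vs(z)^2\,\vs(kz)^n}
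=\frac{p}{z(1-p)^2}\cdot\frac{\prod_i(1-p^{a_i})}{(1-p^k)^n}\,.
$$
The function $\Phi$ is odd and real on the real axis. In the strip
$|\Im z|\le\pi/k$ it decays exponentially and has no pole other than $0$.
Hence
$$
\Res_{z=0}\Phi(z)\,dz=-\frac2\pi\,\Im\int_0^\infty\Phi(x+i\pi/k)\,dx\,.
$$

On the ray of integration write $s=e^{-kx}=u/n$. Then $p^k=-s$ and
$p=(u/n)^{1/k}e^{-i\pi/k}$, and $|dx|=du/(ku)$. Put $\alpha=1+1/k$. There
is $c=c(k)>0$ such that for all $s\in[0,1]$ and all $\alpha'\ge\alpha$
$$
(1+s^{\alpha'})^{1/\alpha'}\le(1+s^\alpha)^{1/\alpha}\le(1+s)\,e^{-cs}\,.
$$
Taking $\alpha'=a_i/k$, we see that the second fraction in $\Phi$ is
bounded by $e^{-cu}$. For fixed $u$ this fraction tends to $e^{-u}$,
because $\prod_i(1-p^{a_i})=1+O(ns^\alpha)$.

Furthermore, $|1-p|$ is bounded below and tends to $1$. The quantity
$\log n/(kz)$ is $O(1+|\log u|)$ and tends to $1$. By dominated
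convergence, along any sequence of partitions with $g\to\infty$,
$$
n^{1/k}\log n\int_0^\infty\Phi(x+i\pi/k)\,dx\ \longrightarrow\
e^{-i\pi/k}\int_0^\infty u^{1/k-1}e^{-u}\,du=e^{-i\pi/k}\,\Gamma(1/k)\,.
$$
The first claim now follows from
$\Gamma(1/k)\,\Gamma(1-1/k)=\pi/\sin(\pi/k)$.

For $k=2$, Theorem~\ref{th:Abelian} bounds the term $\chi(\PH(m/2))$ by
$O\big(2^r(n-1)!/\prod a_i\big)$. This is negligible, since $n-r=2g-2$
and $n\le6g$.
\end{proof}

\subsection{Contribution of curves with automorphisms}
\label{ss:Betti}

\begin{proof}[Proof of Corollary~\ref{cor:Betti}]
The alternating sum $e$ of the Betti numbers of $\PH(m)$ is the orbifold
Euler characteristic of the space of pairs (point, automorphism); see
Appendix~\ref{a:Euler}. As in~\cite{HZ}, we show that the identity
automorphism dominates. More precisely, we claim that
\begin{equation}
\label{eq:twisted}
\big|e-\chi(\PH(m))\big|\le C^n\,\lfloor n/2\rfloor!\,.
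\end{equation}
Here and below $C$ denotes various absolute constants.

Let $\sigma$ be an automorphism of order $N\ge2$ of a point of $\PH(m)$,
represented by a differential $\omega$. It fixes all $P_i$. Suppose that
the quotient curve has genus $h$, and that there are $t$ further branch
points, with ramification indices $l_1,\dots,l_t\ge2$. The
Riemann--Hurwitz formula reads
$$
n=N\Big(2h-2+r+\sum_j(1-1/l_j)\Big)\,.
$$
The bracket is positive, and hence at least $1/6$. It follows that
$N\le6n$, that $2h-2+r\le n/2$, and that $2h+r+t\le2n/N+4$. In
particular,
\begin{equation}
\label{eq:N:bound}
N^{2h+r+t}\le C^n\,.
\end{equation}

Number the $t$ additional branch points, which introduces a factor
$1/t!$. Fix $N$, $h$, $t$ and the local monodromies in
$\Z/N\Z=\langle\sigma\rangle$ at all $r+t$ branch points. We consider only
data that actually occur.

The local monodromy at $P_1$ determines the eigenvalue of $\sigma$ on
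$\omega$. Let $k$ be the order of this root of unity. Then $\omega^k$
descends to a $k$-differential on the quotient. Its orders $m'_i$ at the
branch points are given by $m'_i+k=k\mu_i/N$ at the images of the $P_i$,
and by $m'_{r+j}+k=k/l_j$ at the others. It has no other zeroes or poles.
We thus get a map to $\cP^k_h(m')$.

A point in a fiber of this map is a homomorphism from the first homology
of the punctured quotient to $\Z/N\Z$. It must have the prescribed local
values, and it must lift the holonomy of the $k$-differential under the
surjection $\Z/N\Z\to\Z/k\Z$ given by the eigenvalue. There are exactly
$(N/k)^{2h}$ such homomorphisms. Each defines a connected cover, because
the cover is totally ramified at $P_1$. Each has $N$ deck
transformations. The data therefore contribute
$$
\frac{(N/k)^{2h}}{N\;t!}\,\chi\big(\cP^k_h(m')\big)\,.
$$

Put $n'=2h-2+r+t$. The numbers $m'_i+k$ are positive and have sum $kn'$.
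Estimate the coefficient in~\eqref{eq:main} by the Cauchy inequality on
the circle $|z|=1/k$, using $|S(w)|\le e^{|w|/2}$ for all $w$ and
$|S(w)|\ge1/2$ for $|w|\le1$. This gives
$$
\big|\chi(\cP^k_h(m'))\big|\le C^{n'}k^{2h}\,(n'-1)!\,.
$$
We have $n'\le n+2$, and $(n'-1)!/t!\le2^{n'}\lfloor n/2\rfloor!$ because
$n'-t\le n/2$. For given $N$, $h$ and $t$ there are at most $N^{r+t}$
choices of local monodromies. Summing over all data and
using~\eqref{eq:N:bound}, we obtain~\eqref{eq:twisted}.

Since $\prod\mu_i\le2^n$, the right-hand side of~\eqref{eq:twisted} is
absorbed by the error term in~\eqref{eq:asymptotics}. This proves the
claims about $\PH(m)$.

Finally, $\cH(m)$ is a $\C^*$-bundle over $\PH(m)$. Let $\xi$ be its first
Chern class, so that $\xi^{n+1}=0$. The cokernel of multiplication by
$\xi$ on $H^*(\PH(m);\Q)$ then has dimension at least
$\dim H^*(\PH(m);\Q)/(n+1)$. By the Gysin sequence, this cokernel embeds
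in $H^*(\cH(m);\Q)$.
\end{proof}

%####################################################################
\appendix

\section{An overview of orbifold Euler characteristics}
\label{a:Euler}

Let $X$ be a complex algebraic orbifold, possibly singular. Let $X_j$ be
the set of points of the underlying space that have exactly $j$
automorphisms. The orbifold Euler characteristic of $X$ is
$$
\chi(X)=\sum_j\frac{e(X_j)}{j}\,,
$$
where $e$ is the Euler characteristic with compact supports. For complex
algebraic varieties $e$ coincides with the usual Euler characteristic. If
a variety $Y$ is an unramified cover of $X$ of degree $D$, then
$\chi(X)=e(Y)/D$.

For a constructible function $\phi$ on $X$ one puts
$\int_X\phi\,d\chi=\sum_c c\cdot\chi(\phi^{-1}(c))$. We use the following
rules; see~\cite{Ma} and~\cite{Jo}.
\begin{itemize}
\item The quantity $\chi$ is additive under finite decompositions into
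constructible pieces. Hence the integral is linear in $\phi$.
\item For a morphism $X\to Y$, the Euler characteristic $\chi(X_y)$ of the
fiber is a constructible function of $y$, and
$\chi(X)=\int_Y\chi(X_y)\,d\chi$. A finite fiber is counted with weights
$1/|\Aut|$.
\end{itemize}
Apply the second rule to the space of pairs $(x,\sigma)$ with
$\sigma\in\Aut(x)$. Its orbifold Euler characteristic equals
$\int_X|\Aut(x)|\,d\chi=\sum_je(X_j)$. This is the alternating sum of the
rational Betti numbers of $X$.

\section{Tables of Euler characteristics of low-dimensional strata}
\label{a:tables}

The values below are obtained from Corollary~\ref{cor:strata}. All zeroes
and poles are labeled.

\medskip
\centerline{Strata of Abelian differentials}
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{|c|c||c|c||c|c|}
\hline
m&\chi(\PH(m))&m&\chi(\PH(m))&m&\chi(\PH(m))\\
\hline
(2)&-1/40&(1^4)&11/3&(3,2,1)&-96/5\\
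(1^2)&1/30&(6)&-1169/720&(2^3)&-187/10\\
(4)&-55/504&(5,1)&27/5&(3,1^3)&544/5\\
(3,1)&16/63&(4,2)&75/16&(2^2,1^2)&504/5\\
(2^2)&15/56&(3^2)&188/45&(2,1^4)&-648\\
(2,1^2)&-6/7&(4,1^2)&-200/9&(1^6)&4708\\
\hline
\end{array}
$$

In genera $2$ and $3$ these values agree with the computer calculations
of~\cite{CMZ}. There is also an independent check in each genus. The
strata with unlabeled zeroes fill the projectivized Hodge bundle, whose
Euler characteristic is $g\,\chi(\cM_g)$. Divide each entry by the
factorials of the multiplicities in $m$ and add the results. For
$g=2,3,4$ one gets $-1/120$, $1/336$ and $-1/360$, as required.

\medskip
\centerline{Strata of quadratic differentials}
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{|c|c||c|c||c|c|}
\hline
m&\chi(\PQ(m))&m&\chi(\PQ(m))&m&\chi(\PQ(m))\\
\hline
(1,-1^5)&-6&(2^2)&-1/8&(4,1,-1)&6/5\\
(1^2,-1^2)&-1/2&(5,-1)&-7/15&(3,2,-1)&5/3\\
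(3,-1^3)&-5/2&(2,1^2)&1/5&(1^4)&-1\\
\hline
\end{array}
$$

For example, $\PQ(2^2)$ parametrizes curves of genus two with an ordered
pair of distinct Weierstrass points. Its Euler characteristic is
therefore $30\,\chi(\cM_2)=-1/8$.

\end{document}
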